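\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=0pt}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{\textbf{Smooth isometric embeddings of closed surfaces in four-space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
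\maketitle

\begin{abstract}
We prove that every closed Riemannian surface other than the projective plane has a smooth isometric embedding into $\R^4$. The projective plane has one as soon as its Gauss curvature is negative somewhere. Both statements follow from an h-principle: apart from an obstruction in nonnegative curvature, strictly short embeddings of a closed surface into $\R^4$ are uniform limits of smooth isometric embeddings.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020).} Primary 53C42; Secondary 58C15, 57R40.

\smallskip
\noindent\textbf{Keywords and phrases.} Isometric embeddings, surfaces in four-space, h-principle, corrugations, Nash--Moser iteration.

\section{Introduction}
Suppose $M$ is a closed connected surface with a smooth Riemannian metric $g$. A map $u:M\to\R^q$ is isometric if, in local coordinates,
\begin{equation}\label{eq:iso}
(g_u)_{ij}:=\partial_iu\cdot\partial_ju=g_{ij}.
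\end{equation}
These are three equations for $q$ unknown functions. For $q=3$ there is in general no smooth solution, since a closed surface in $\R^3$ has a point of positive curvature. Nash \cite{Nash56} proved that there is always a smooth isometric embedding for $q=17$. Gromov and Rokhlin \cite{GR} lowered the dimension to $10$, and Gromov \cite[Section 3.2.4]{PDR} lowered it to $5$.

This leaves $q=4$, the first dimension in which \eqref{eq:iso} is underdetermined. One obstruction is known: a projective plane of positive curvature has no smooth isometric embedding into $\R^4$ \cite[Appendix 4]{GR}. It is this example which makes Gromov's bound optimal, see \cite{Petrunin}. In low regularity the obstruction disappears, by the theorem of Nash and Kuiper \cite{Nash54,Kuiper}, and Cao and Sz\'ekelyhidi \cite{CS} obtain embeddings of class $C^{1,\theta}$ for $\theta<1/3$. In the smooth category, Poznyak \cite{Poznyak} constructed isometric immersions of compact discs into $\R^4$. The strongest result known to us is the recent theorem of OpenAI \cite{OpenAI} that every closed Riemannian surface has a smooth isometric \emph{immersion} into $\R^4$. An immersion may intersect itself, and transverse double points of a surface in $\R^4$ survive small perturbations. So the embedding problem remains.

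\begin{question}\label{q:1}
Does every closed orientable Riemannian surface have a smooth isometric embedding into $\R^4$? Among all closed surfaces, is the projective plane the only exception?
\end{question}

Gromov has proposed that smooth isometric maps should be flexible as soon as the system is underdetermined, see \cite{PDR,Gromov17}. For surfaces this suggests a stronger question.

\begin{question}\label{q:2}
Which short embeddings $M\to\R^4$ can be approximated uniformly, within their isotopy class, by smooth isometric embeddings?
\end{question}

We answer both parts of Question \ref{q:1} affirmatively. For Question \ref{q:2} we show that all of them can, unless the curvature is everywhere nonnegative and the normal Euler number is nonzero.

\subsection{Mathematical preliminaries}
All maps and metrics are $C^\infty$. An immersion $u:M\to\R^4$ is \emph{strictly short} if $g-g_u$ is positive definite. We write $\II_u$ for its second fundamental form, and call $z\in M$ a \emph{planar point} if $\II_u(z)=0$. The normal bundle of $u$ has the same orientation character as $M$. Its twisted Euler class is therefore an integer $e(u)$, the \emph{normal Euler number}. It counts with signs the zeros of a generic normal field, and is invariant under regular homotopy. For an embedding of an orientable surface $e(u)=0$, while $e(u)\ne0$ for every embedding of $\R P^2$ \cite{Whitney}.

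We call $u'$ an \emph{$\eta$-deformation} of the immersion $u$ if $u'$ is an immersion without planar points, $\sup|u'-u|<\eta$, and $u'$ is regularly homotopic to $u$. If $u$ is an embedding, we require in addition that $u'$ is an embedding isotopic to $u$.

\begin{theorem}\label{thm:main}
Let $u_0:M\to\R^4$ be a strictly short immersion or embedding. The following are equivalent.
\begin{enumerate}
\item Either $e(u_0)=0$, or the Gauss curvature of $g$ is negative at some point.
\item For every $\eta>0$ there is an $\eta$-deformation $u\in C^\infty(M;\R^4)$ of $u_0$ with $g_u=g$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
If $M$ is not diffeomorphic to $\R P^2$, then $(M,g)$ has a smooth isometric embedding into every open ball of $\R^4$. The same holds for $M=\R P^2$ if the curvature is negative at some point.
\end{corollary}

\begin{remark}
Together with \cite{GR}, this decides the embedding problem for all closed Riemannian surfaces except projective planes whose curvature has minimum exactly zero. We leave that case open. An isometric embedding of such a surface would need a planar point.
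\end{remark}

\subsection{Overview of the proof}
\subsubsection*{The construction of Sz\'ekelyhidi and Ziener}
Our strategy comes from the construction of unit-length divergence-free vector fields in \cite{SZ}. In that problem there is no room to separate the oscillations which reduce the error from the nondegeneracy which allows a final correction. The solution found in \cite{SZ} is to refine a corrugation of frequency $\lambda$ until its error is $O(\lambda^{-L})$, with $L$ arbitrary. One keeps only a weak nondegeneracy condition, which survives corrugation with polynomial bounds. A Nash--Moser theorem with a polynomial smallness threshold then removes the error. We also use their device of dividing the defect into many equal stages.

\subsubsection*{Our construction}
As in \cite{Nash54} we add one primitive metric $\rho^2d\varphi^2$ at a time, but each addition is exact. We call the level curves of $\varphi$ \emph{leaves}.

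\textbf{Building block.} To be accurate to high order, a corrugation should take place in the plane $E$ orthogonal to the osculating plane of the leaves in $\R^4$. This is familiar from Janet's equations, see \cite[Section 3.1]{PDR}. We choose leaves with nonzero geodesic curvature. Then $E$ is transverse to the surface, so the corrugated surface is locally a graph over $E^\perp$. It stays embedded however large the loops are.

\textbf{Nash--Moser correction.} Our nondegeneracy condition is the absence of planar points. It allows us to solve the linearized equation approximately for oscillating right-hand sides. Slowly varying errors are produced instead by the quadratic term, using small waves and the iteration of K\"all\'en \cite{Kallen}. This gives a Newton-type scheme in the manner of Moser \cite{Moser}.

\textbf{The winding number.} To cut off a corrugation, we need the normal curvature vector of the leaves to be nonzero along a curve surrounding $\supp\rho$, with winding number zero. We arrange this by bending the surface isometrically along a polygon. If the curvature is nonnegative away from the corrugation, the winding number is $\pm e(u)$. Otherwise we lead the polygon to a point of negative curvature, where the winding number can be changed at will. This is the origin of the alternative in Theorem \ref{thm:main}.

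We do not rely on \cite{OpenAI}. That work must meet similar analytic difficulties and we have not compared the proofs, so we claim no priority for the tools of Sections \ref{sec:short}--\ref{sec:NM}. The new results are the embedding theorem and the h-principle.

\section{Preliminaries}
Pointwise norms and the $C^k$ norms $\|\cdot\|_k$ refer to $g$. We write $\odot$ for the symmetrized product, so that $g_u=du\odot du$, and extend it complex bilinearly. The $m$-jet of $u$ is $j^mu$. For $t\ge1$ there are linear smoothing operators $S_t$ on tensor fields over $M$ with
\begin{equation}\label{eq:smoothing}
\|S_ta\|_{k+l}\le C_{k,l}t^l\|a\|_k,\qquad \|a-S_ta\|_k\le C_{k,l}t^{-l}\|a\|_{k+l}\qquad(k,l\ge0),
\end{equation}
see \cite[Appendix A]{Hormander}. A tangent direction $v$ is \emph{asymptotic} if $\II_u(v,v)=0$. At a point which is not planar there are at most two asymptotic directions.

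\begin{lemma}\label{lem:sign}
Let $u:M\to\R^4$ be an immersion, $K$ the curvature of $g_u$ at a point, and $H$ the $g_u$-trace of $\II=\II_u$ there.
\begin{enumerate}
\item If $K\ge0$, then $\II(v,v)\cdot\II(w,w)\ge0$ and $H\cdot\II(w,w)\ge|\II(w,w)|^2$ for all $g_u$-unit vectors $v,w$. In particular $H\neq0$ unless the point is planar.
\item If $K<0$, there is $w$ such that the real quadratic form $\II(w,w)\cdot\II$ has signature $(1,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Gauss equation $\II(v,v)\cdot\II(w,w)=|\II(v,w)|^2+K|v\wedge w|_{g_u}^2$ gives (i). Suppose conversely that all these products are nonnegative. Then the vectors $\II(v,v)$ lie in a closed quadrant of the normal plane. In the corresponding orthonormal basis both components of $\II$ are positive semidefinite, so $K=\det\II^1+\det\II^2\ge0$. Hence, if $K<0$, some form $\II(w,w)\cdot\II$ takes a negative value. It is then positive at $w$.
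\end{proof}

\begin{definition}
A function $\varphi$ is \emph{curved} for a metric on a set if, at each point of the set, $d\varphi\ne0$ and the Hessian $\nabla^2\varphi$ does not vanish on $\ker d\varphi$.
\end{definition}

Equivalently, the leaves have nonzero geodesic curvature. On compact sets this property is stable under $C^2$-small changes of $\varphi$ and $C^1$-small changes of the metric.

The following two correction results are proved in Section \ref{sec:NM}.

\begin{proposition}\label{prop:exact}
There is $P\in\mathbb N$ with the following property. Let $u_\lambda:M\to\R^4$ be immersions and $h_\lambda$ metrics, defined for large $\lambda$, such that
\[
\|u_\lambda\|_k\le C_k\lambda^k,\quad\|h_\lambda\|_k\le C_k\quad(k\ge0),\qquad g_{u_\lambda}\ge c\,g,\quad|\II_{u_\lambda}|\ge c>0,
\]
and $\|h_\lambda-g_{u_\lambda}\|_0\le C\lambda^{-P}$, with constants independent of $\lambda$. Then for large $\lambda$ there is a smooth immersion $u'_\lambda$ without planar points such that $g_{u'_\lambda}=h_\lambda$ and $\|u'_\lambda-u_\lambda\|_3\le\lambda^{-1}$.
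\end{proposition}

\begin{proposition}\label{prop:approx}
Let $u$ be an immersion without planar points, $m\ge3$ and $L\in\mathbb N$. Let $F_\eps:J^m(M,\R^4)\to S^2T^*M$ be smooth fibre-preserving maps, supported in a fixed compact set, with $\|F_\eps\|_{C^k}\le C_k\eps$ for all $k$. Then for small $\eps>0$ there are smooth maps $u_\eps$ such that $u_\eps\to u$ in $C^m$ and
\[
\|g_{u_\eps}+F_\eps(j^mu_\eps)-g_u\|_0\le\eps^L,\qquad\|u_\eps\|_{m+k}\le C'_k\eps^{-k}\quad(k\ge0).
\]
\end{proposition}

\section{Global Short Map}\label{sec:short}
In this section we prepare the initial map and fix the primitive metrics to be added.

\begin{proposition}\label{prop:prep}
Assume {\normalfont(i)} of Theorem \ref{thm:main} and let $\eta>0$. There are an $\eta$-deformation $u$ of $u_0$, smooth closed discs $D_1,\dots,D_n\subset M$, functions $\varphi_j$ defined near $D_j$, and smooth $\rho_j\ge0$ supported in the interior of $D_j$, such that the metrics
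\[
h_j=g_u+\sum_{i\le j}\rho_i^2\,d\varphi_i^2
\]
have the following properties.
\begin{enumerate}
\item We have $h_n=g$, and $\varphi_j$ is curved for $h_{j-1}$ on $D_j$.
\item If $e(u_0)\ne0$, then $h_{j-1}$ has negative curvature at some point outside $D_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $u$ so close to $u_0$ in $C^1$ that it is strictly short and the segment from $u_0$ to $u$ consists of immersions, respectively embeddings. Write $g_t=(1-t)g_u+tg$ for $0\le t\le1$.

\textbf{Step 1: The initial map.} Suppose $e(u_0)\ne0$. Choose coordinates $x$ centred at a point $z$ where $g$ has negative curvature, a unit normal vector $\nu$ to $u_0$ at $z$, and a cutoff $\chi$ equal to $1$ near $0$. Set
\[
u=u_0+\tfrac A2(x_1^2-x_2^2)\chi(x/r)\nu .
\]
The $1$-jet of $g_u$ at $z$ does not depend on $A$ or $r$. By the Gauss equation $R_{1212}(g_u)(z)=-A^2+O(A)$, where $R_{1212}$ is the curvature times the determinant of the metric. This quantity is a linear function of the second derivatives of the metric plus a smooth function of its $1$-jet. Hence at $z$
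\[
R_{1212}(g_t)\le(1-t)\bigl(R_{1212}(g_u)+C\bigr)+tR_{1212}(g)
\]
with $C$ independent of $A$. Fix $A$ so that this is negative for all $t$, and then take $r$ small. If $e(u_0)=0$, set $u=u_0$ instead.

Planar points are defined by six independent equations on the $2$-jet. By Thom's transversality theorem a further $C^\infty$-small perturbation removes them. If $e(u_0)\ne0$, all $g_t$ now have negative curvature on a fixed closed ball $U$ around $z$.

\textbf{Step 2: Decomposition.} At any point write $g-g_u=\xi_1^2+\xi_2^2+\xi_3^2$ with pairwise independent covectors $\xi_i$. In coordinates centred there put $\phi_i=\xi_i\cdot x+A'|x|^2$. For large $A'$ the Hessians of the $\phi_i$ at the origin are positive definite for every $g_t$. On a small closed disc the $\phi_i$ are therefore curved for all $g_t$, and $g-g_u=\sum c_i\,d\phi_i^2$ with smooth $c_i>0$. If $e(u_0)\ne0$ we take the disc so small that it does not contain $U$. A finite partition of unity by squares gives $g-g_u=\sum_{i=1}^{n_0}r_i^2d\phi_i^2$, where each $r_i\ge0$ is smooth and supported inside such a disc.

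Now repeat the list of the $n_0$ tensors $J^{-1}r_i^2d\phi_i^2$ exactly $J$ times. Every resulting metric $h_j$ is within $C/J$ of some $g_t$ in $C^2$. For large $J$ both properties follow.
\end{proof}

\section{Local Perturbations}\label{sec:local}
Throughout this section $u$ is an immersion without planar points, $\Omega\subset M$ is an open subset of an open disc, and $\varphi\in C^\infty(\Omega)$ has no critical points. Fix vector fields $X,Y$ on $\Omega$ with $X\varphi=1$, $Y\varphi=0$ and $g_u(Y,Y)=1$. We identify the normal bundle over the disc with the trivial bundle $\mathbb C$, and write
\[
B=\II_u(Y,Y).
\]

\begin{proposition}[Corrugation]\label{prop:corr}
Suppose that $\Omega$ is an open disc, $\varphi$ is curved for $g_u$, and $0\le\rho\in C_c^\infty(\Omega)$. Suppose that on an open set $O\subset\Omega$ containing $\Omega\cap\{\rho=0\}$ the field $B$ is nowhere zero and has a continuous real argument. Then for every $\eta>0$ there is an $\eta$-deformation $u'$ of $u$ with $g_{u'}=g_u+\rho^2d\varphi^2$.
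\end{proposition}

\begin{proposition}[Bending]\label{prop:bend}
Suppose that $B\ne0$ on $\Omega$. Let $\nu$ be a unit normal field orthogonal to $B$, and let $t\in C_c^\infty(\Omega)$. For small $\eps>0$ there are immersions $u'_\eps$ without planar points such that $g_{u'_\eps}=g_u$ and, as $\eps\to0$,
\[
\|u'_\eps-u\|_1\to0,\qquad\bigl\|\II_{u'_\eps}-\II_u-t\cos(\varphi/\eps)\,d\varphi^2\,\nu\bigr\|_0\to0 .
\]
\end{proposition}

In both situations $Yu$ and $YYu$ are linearly independent on $\Omega$. For a map $w$ whose $2$-jet is close to that of $u$, put
\[
E=\{Yw,YYw\}^\perp\subset\R^4,\qquad V=\text{the orthogonal projection of $Xw$ to $E$}.
\]
We regard $E$ and $V$ as functions of $j^2w$. An overline denotes the mean over $\vt\in\R/2\pi\mathbb Z$, and $\partial_\vt^{-1}$ is the primitive of mean zero. Fix a compact set $\Sigma\subset\Omega$ and a smooth $\rho$ supported in $\Sigma$. A \emph{family of loops} is a smooth map $\gamma(j^2w,\vt)\in E$, defined for jets in a neighbourhood of $j^2u(\Omega)$, such that
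\begin{equation}\label{eq:loops}
\overline\gamma=V,\qquad|\gamma|^2=|V|^2+\rho^2>0,\qquad\gamma=V\ \text{ over }\Omega\setminus\Sigma .
\end{equation}

\begin{lemma}\label{lem:profile}
Given a family of loops, for small $\eps>0$ there are immersions $u'_\eps$ without planar points such that $g_{u'_\eps}=g_u+\rho^2d\varphi^2$ and, uniformly on $M$,
\begin{equation}\label{eq:C1}
u'_\eps=u+o(1),\qquad du'_\eps=du+(\gamma-V)(j^2u,\varphi/\eps)\,d\varphi+o(1).
\end{equation}
\end{lemma}

\begin{proof}
By a \emph{profile} we mean a smooth function of $\vt$ and of a finite jet of $w$, which is defined when $j^2w$ lies in a fixed small neighbourhood of $j^2u(M)$ and vanishes over $M\setminus\Sigma$. The fields $X,Y$ act on profiles by total differentiation with $\vt$ fixed. After the substitution $\vt=\varphi/\eps$, differentiation along $X$ becomes $X_\eps=X+\eps^{-1}\partial_\vt$, while $Y$ is unchanged.

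\textbf{Step 1: Leading profile.} Let $L=P$ be the exponent of Proposition \ref{prop:exact}. We look for
\begin{equation}\label{eq:ansatz}
U=w+\sum_{j=0}^L\eps^{j+1}W_j,\qquad W_0=\partial_\vt^{-1}(\gamma-V)\in E,
\end{equation}
with profiles $W_j$. We measure the error by the triple
\[
\mathcal D(U)=\Bigl(|X_\eps U|^2-|Xw|^2-\rho^2,\ \ X_\eps U\cdot YU-Xw\cdot Yw,\ \ \eps^{-1}\bigl(|YU|^2-|Yw|^2\bigr)\Bigr).
\]
It is a polynomial in $\eps$ whose coefficients are profiles. Put $Z=Xw+\gamma-V$. By \eqref{eq:loops} we have $|Z|^2=|Xw|^2+\rho^2$ and $Z\cdot Yw=Xw\cdot Yw$. Moreover, for every $W$,
\begin{equation}\label{eq:parts}
Yw\cdot YW=Y(Yw\cdot W)-YYw\cdot W,
\end{equation}
which vanishes if $W\in E$. Hence $\mathcal D(U)$ has no constant term.

\textbf{Step 2: Induction.} For $j=1,\dots,L$ we choose $W_j$ so that the coefficient of $\eps^j$ in $\mathcal D(U)$ is independent of $\vt$. Adding $\eps^{j+1}W$ to $U$ changes $\mathcal D(U)$ by
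\begin{equation}\label{eq:change}
\eps^j\bigl(2Z\cdot\partial_\vt W,\ Yw\cdot\partial_\vt W,\ 2Yw\cdot YW\bigr)+O(\eps^{j+1}).
\end{equation}
Let $(e_1,e_2,e_3)$ be the coefficient of $\eps^j$ before this addition. Define $W'\in E^\perp$ by
\[
Yw\cdot W'=a:=-\partial_\vt^{-1}(e_2-\overline{e_2}),\qquad YYw\cdot W'=Ya+\tfrac12e_3,
\]
and put $b=-\frac12e_1-Z\cdot\partial_\vt W'$.

Let $\gamma^\perp$ be the rotation of $\gamma$ by a right angle in $E$. The symmetric endomorphism $\mathcal A=V\otimes V+\overline{\gamma^\perp\otimes\gamma^\perp}$ of $E$ is positive definite. Indeed, suppose $\zeta\ne0$ and $\zeta\cdot\gamma^\perp\equiv0$. Since $\gamma$ has constant positive length, it is then constant and parallel to $\zeta$, so $\zeta\cdot V\ne0$. Set $\zeta=-|\gamma|^{-2}\mathcal A^{-1}\overline{b\gamma}$. With this choice the right-hand side of
\[
\partial_\vt W''=\bigl(b|\gamma|^{-2}+\zeta\cdot V\bigr)\gamma+(\zeta\cdot\gamma^\perp)\gamma^\perp
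\]
has mean zero, so the equation defines a profile $W''\in E$ of mean zero. The projection of $Z$ to $E$ is $\gamma$, whence $Z\cdot\partial_\vt W''=b+|\gamma|^2\zeta\cdot V$. Take $W_j=W'+W''$. By \eqref{eq:parts} and \eqref{eq:change}, the new coefficient of $\eps^j$ is $(2|\gamma|^2\zeta\cdot V,\overline{e_2},0)$, which does not depend on $\vt$.

\textbf{Step 3: The mean error.} Let $m\geq3$ exceed by at least two the order of every jet occurring in $U$ and $\mathcal D(U)$. Write $\widehat w$ for the map obtained from \eqref{eq:ansatz} by setting $\vt=\varphi/\eps$. By Step 2, uniformly for $w$ in a $C^m$-neighbourhood of $u$,
\[
g_{\widehat w}=g_w+\rho^2d\varphi^2+F_\eps(j^mw)+O(\eps^{L+1})\quad\text{in }C^0 .
\]
Here $F_\eps$ is a polynomial in $\eps$ without constant term and is independent of $\vt$. Multiply $F_\eps$ by a fixed cutoff equal to $1$ near $j^mu(M)$, and let $u_\eps$ be given by Proposition \ref{prop:approx}. By the chain rule the map $\widehat u_\eps$ satisfies
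\[
\|g_{\widehat u_\eps}-g_u-\rho^2d\varphi^2\|_0\le C\eps^P,\qquad\|\widehat u_\eps\|_k\le C_k\eps^{-k},
\]
as well as the expansions \eqref{eq:C1}.

\textbf{Step 4: Conclusion.} Outside $\Sigma$ we have $\widehat u_\eps=u_\eps$, which tends to $u$ in $C^2$. On $\Sigma$ we have
\[
(X\widehat u_\eps,\,Y\widehat u_\eps,\,YY\widehat u_\eps)=\bigl(Z(j^2u,\varphi/\eps),\,Yu,\,YYu\bigr)+o(1).
\]
The three vectors on the right are uniformly independent, because $Z$ has the nonzero component $\gamma$ in $E$. So $YY\widehat u_\eps$ stays away from the tangent plane of $\widehat u_\eps$. Thus $|\II_{\widehat u_\eps}|\ge c>0$ on $M$. Proposition \ref{prop:exact} with $\lambda=1/\eps$ gives $u'_\eps$, and $\|u'_\eps-\widehat u_\eps\|_3\le\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bend}]
Since $B\ne0$, the vectors $Xu,Yu,YYu$ are independent, so $V\ne0$. We run the preceding proof with $\rho=0$, $\gamma=V$ and $\Sigma=\supp t$. Then $W_0=0$ and $Z=Xw$. At $j=1$ we make the different choice $W_1=-t\cos\vt\,\nu_w$, where $\nu_w$ is the unit vector near $\nu$ orthogonal to $Xw,Yw,YYw$. By \eqref{eq:parts} and \eqref{eq:change} the coefficient of $\eps$ in $\mathcal D(U)$ is zero, so the induction continues from $j=2$. We obtain
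\[
u'_\eps=u-\eps^2t\cos(\varphi/\eps)\nu+o(1)\quad\text{in }C^2 .
\]
For both $u$ and $u_\eps'$ the second fundamental form is the Hessian with respect to $g_u$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corr}]
\textbf{Step 1: Transversality.} For $w=u$ write $YYu=\kappa\mathbf t+B$, where $\mathbf t$ is a unit tangent vector orthogonal to $Yu$. Since $\varphi$ is curved, $\kappa\ne0$. Hence $E$ meets the tangent plane only in $0$, and projects isomorphically onto the normal plane. We have
\[
V=(Xu\cdot\mathbf t)\bigl(\mathbf t-\kappa|YYu|^{-2}YYu\bigr),\qquad Xu\cdot\mathbf t\ne0,
\]
so this isomorphism takes $V$ to a nowhere zero real multiple of $B$. Identify $E$ isometrically with $\mathbb C$, smoothly over a neighbourhood of $j^2u(\Omega)$. After shrinking this neighbourhood, $V$ is nonzero over $O$ and has a smooth real argument there.

\textbf{Step 2: Loops.} We use Kuiper's profile near $\{\rho=0\}$, and elsewhere the reparametrization which is standard in convex integration. Let $J_0(a)=\overline{\cos(a\sin\vt)}$ be the Bessel function and $a_*<\pi$ its first positive zero. The map $a\mapsto\operatorname{sgn}(a)(J_0(a)^{-2}-1)^{1/2}$ is a diffeomorphism of $(-a_*,a_*)$ onto $\R$. Over $O$ let $a\geq 0$ be the preimage of $\rho/|V|$. Then $J_0(a)=|V|/r$, where $r=(|V|^2+\rho^2)^{1/2}$.

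Choose $\chi_1,\chi_2\in C^\infty(\Omega;[0,1])$ with supports, relative to $\Omega$, contained in $O$. We require $\chi_1=1$ near $\{\rho=0\}$ and $\chi_2=1$ on $\supp\chi_1$. Put
\[
\omega(s)=\exp i\Bigl(\chi_2\arg V+\bigl(\chi_1a+4(1-\chi_1)\bigr)\sin s\Bigr).
\]
Where $\rho>0$, the point $V/r$ is interior to the convex hull of the image of $\omega$. Indeed, if $\chi_1=0$, the image is the whole unit circle and $|V|<r$. If $\chi_1>0$, it contains the arc traced by $\exp i(\arg V+a\sin s)$; here $a>0$, and this curve has mean $V/r$. Consequently
\[
\zeta\longmapsto\int_0^{2\pi}\exp\bigl(\zeta\cdot(\omega(s)-V/r)\bigr)\,ds,\qquad\zeta\in E,
\]
is proper and has positive definite Hessian. Its minimum point $\zeta$ depends smoothly on the jet. Where $\chi_1=1$ we have $\zeta=0$, so $\zeta$ extends smoothly by zero over $\{\rho=0\}$. Define a diffeomorphism $s\mapsto\vt$ of the circle by $\vt(0)=0$ and $d\vt/ds$ proportional to $\exp(\zeta\cdot\omega(s))$. Then $\gamma=r\,\omega(s(\vt))$ satisfies \eqref{eq:loops} with $\Sigma=\supp\rho$. Let $u'_\eps$ be given by Lemma \ref{lem:profile}.

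\textbf{Step 3: Embeddedness.} Put $u^s=(1-s)u+su'_\eps$ for $0\le s\le1$. For $z\in M$ choose a linear map $\pi:\R^4\to\R^2$ which is injective on the tangent plane of $u$ at $z$. If $z\in\Sigma$, Step 1 allows us to take $\ker\pi=E(j^2u(z))$. The vector $\gamma-V$ is bounded, lies in $E$ and vanishes outside $\Sigma$. So by \eqref{eq:C1}, on a small convex coordinate neighbourhood of $z$ and for all small $\eps$, the differential $d(\pi u^s)$ is as close as we wish to the invertible matrix $d(\pi u)(z)$. Thus $u^s$ is an injective immersion on a neighbourhood of $z$ which does not depend on $s$ or $\eps$.

By compactness there is $r_0>0$ such that, for small $\eps$, every $u^s$ is an immersion and separates distinct points at distance less than $r_0$. If $u$ is an embedding, all other pairs of points are separated too, because $u^s\to u$ uniformly. Hence $u'_\eps$ is an $\eta$-deformation for small $\eps$.
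\end{proof}

\section{Nash--Moser Iteration}\label{sec:NM}
Propositions \ref{prop:exact} and \ref{prop:approx} both follow by iterating the next lemma. Fix $m\ge3$ and a metric $h$, and write
\[
\Phi(u)=g_u+F_\eps(j^mu),
\]
where $F_\eps$ is as in Proposition \ref{prop:approx}. We allow $\eps=0$, in which case $F_\eps=0$. For $\Lambda\ge2$, call $u$ \emph{$\Lambda$-nondegenerate} if
\[
\|u\|_m\le\Lambda,\qquad g_u\ge\Lambda^{-1}g,\qquad|\II_u|\ge\Lambda^{-1}.
\]

\begin{lemma}\label{lem:newton}
There is $p\ge2$, depending only on $(M,g)$ and $m$, such that the following holds. For each integer $N\ge200m$ put $s=s(N)=6N+42m$. There are constants $T_N$ and $C_{k,N}$, with $C_{k,N}\le T_N$ for $k\le s$, with this property. If $u$ is $\Lambda$-nondegenerate, $\tau\ge\Lambda^p$, $\eps\le\tau^{-51m}$ and
\begin{equation}\label{eq:state}
\tau\ge T_N,\qquad\|h-\Phi(u)\|_0\le\tau^{-2N},\qquad\|u\|_s\le\tau^{20s},
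\end{equation}
then there is a smooth map $v$ such that, with $\tau_+=\tau^{13/10}$,
\begin{gather}
\|v\|_k\le C_{k,N}\,\tau^{2-N+25k}\qquad(k\ge0),\label{eq:v}\\
\|h-\Phi(u+v)\|_0\le\tau_+^{-2(N+1)},\qquad\|u+v\|_s\le\tau_+^{20s}.\label{eq:new}
\end{gather}
The constants depend on $h$ only through bounds for its $C^k$ norms. They do not depend on $u,\Lambda,\tau$ or $\eps$.
\end{lemma}

\begin{proof}
We write $a\prec A$ if $\|a\|_k\le C_{k,N}A\tau^{22k}$ for every $k\ge0$. This relation is multiplicative, and a derivative costs a factor $\tau^{22}$. The letter $c$ denotes exponents which depend only on $(M,g)$ and $m$, and not on $k$ or $N$. Finitely many of them occur, and we choose $p$ so that $\Lambda^c\le\tau^{1/2}$ for all of them. We increase $T_N$ whenever needed.

\textbf{Step 1: Smoothing.} Let $f=h-\Phi(u)$, $\tilde u=S_{\tau^{21}}u$ and $\tilde f=S_{\tau^{21}}f$. The chain rule and interpolation give
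$\|f\|_{s-m}\le C\Lambda^s(1+\|u\|_s)\le C\tau^{41s/2}$. Hence \eqref{eq:smoothing} and the choice of $s$ yield
\begin{equation}\label{eq:tails}
\|f-\tilde f\|_0\le C\tau^{-3N},\qquad\|u-\tilde u\|_m\le C\tau^{-6N},\qquad\tilde f\prec\tau^{-2N}.
\end{equation}
Also $\|\tilde u\|_{m+k}\le C_k\Lambda\tau^{21k}$, and $\tilde u$ is $2\Lambda$-nondegenerate. Write $\tilde g=g_{\tilde u}$ and $\II=\II_{\tilde u}$.

The geometric quantities used below are formed from $j^2\tilde u$ and the differentials of the phases by sums, products, and real powers of functions bounded below by $\Lambda^{-c}$. Each such quantity $a$ satisfies
\[
\|a\|_1\le\Lambda^c,\qquad\|a\|_k\le C_k\Lambda^{c(k+1)}\tau^{21k}.
\]
So $a\prec\Lambda^c$, and $a\prec1$ if $|a|\le1$. Likewise, all derivatives of $F_\eps$ evaluated at $j^m\tilde u$ are $\prec\eps$. Taylor's formula reads
\begin{equation}\label{eq:taylor}
\Phi(\tilde u+v)=\Phi(\tilde u)+\mathcal Lv+Q(v,v)+O(\|v\|_m^3),
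\end{equation}
where, with fibre derivatives of $F_\eps$ taken at $j^m\tilde u$,
\[
\mathcal Lv=2\,d\tilde u\odot dv+F_\eps'\,j^mv,\qquad Q(v,v')=dv\odot dv'+\tfrac12F_\eps''(j^mv,j^mv').
\]

\textbf{Step 2: Phases.} Call a function $\psi$ on an open set \emph{admissible} if $|d\psi|\ge\Lambda^{-c}$, $\|d\psi\|_k\le C_k\Lambda^c$ for all $k$, and $|\II(y,y)|\ge\Lambda^{-c}$ for unit vectors $y\in\ker d\psi$.

At any point we can choose three $\tilde g$-unit covectors $\xi_i$ whose kernels meet at angles $\pi/3$ and are not asymptotic. By compactness and homogeneity in $\II$, this can be done so that the values of $|\II|$ on these kernels are at least a fixed multiple of the $\tilde g$-norm of $\II$. The $\xi_i^2$ form a basis of the symmetric tensors, and $\tilde g=\frac23\sum\xi_i^2$. Extend $\xi_i$ to the differential of a function $\ell_i$ which is linear in a chart of a fixed finite atlas. On a ball of radius $\Lambda^{-c}$ the $\ell_i$ are admissible. On this ball every symmetric tensor $q$ equals $\sum\Theta_i(q)\,d\ell_i^2$, where $\Theta_i$ is linear and $\frac12\le\Theta_i(\tilde g)\le1$.

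Cover $M$ by such balls, each meeting a bounded number of others, with a subordinate partition $\sum\chi^2=1$ satisfying $\chi\prec1$. Let $\iota$ run over the pairs consisting of a ball and an index $i\in\{1,2,3\}$. As in \cite{DLS}, we separate neighbouring waves by a finite colouring. Choose positive integers $n_\iota$, bounded in terms of $(M,g)$, which are different for distinct indices whose balls meet. Put $\psi_\iota=R^{n_\iota}\ell_\iota$, where $R$ is a sufficiently large fixed power of $\Lambda$. For $\iota\ne\iota'$ one summand dominates in $\psi_\iota\pm\psi_{\iota'}$. Hence, with a larger $c$, all the phases
\begin{equation}\label{eq:phases}
\psi_\iota,\qquad2\psi_\iota,\qquad\psi_\iota\pm\psi_{\iota'}\quad(\iota\ne\iota')
\end{equation}
are admissible on their domains. If $q-\tilde g\prec\tau^{-1}$, then $\Theta_\iota(q)\prec1$ and, for large $\tau$, $\Theta_\iota(q)\ge\frac14$. The amplitudes $a_\iota(q)=R^{-n_\iota}\chi_\iota\Theta_\iota(q)^{1/2}$ then satisfy
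\begin{equation}\label{eq:amp}
\sum_\iota a_\iota(q)^2d\psi_\iota^2=q,\qquad a_\iota(q)\prec1,\qquad a_\iota(q)-a_\iota(q')\prec\Lambda^cA,
\end{equation}
where $q'$ is a second such tensor with $q-q'\prec A$.

\textbf{Step 3: Oscillating solutions of the linearized equation.} Let $\mu=\tau^{24}$ and let $\psi$ be admissible, so that $\|e^{i\mu\psi}\|_k\le C_k\tau^{25k}$. For a complex $1$-form $\alpha$ and a complex normal field $\nu$ of $\tilde u$, put
\[
\mathcal W(\alpha,\nu)=e^{i\mu\psi}\bigl(\nu+(i\mu)^{-1}d\tilde u(\alpha^\sharp)\bigr).
\]
Here $\sharp$ and the covariant derivative below refer to $\tilde g$. From the identity $d\tilde u\odot d(d\tilde u(\alpha^\sharp)+\nu)=\operatorname{sym}\nabla\alpha-\nu\cdot\II$ we get
\[
\mathcal L\mathcal W=e^{i\mu\psi}(\sigma+\mathcal E),\qquad\sigma(\alpha,\nu)=2\,d\psi\odot\alpha-2\,\nu\cdot\II .
\]
The differential operator $\mathcal E$ consists of $2(i\mu)^{-1}\operatorname{sym}\nabla\alpha$ and the contribution of $F_\eps'$. If $(\alpha,\nu)\prec A$, then
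\[
\mathcal E(\alpha,\nu)\prec\Lambda^c(\tau^{22-24}+\eps\tau^{25m})A\prec\Lambda^c\tau^{-2}A .
\]

Let $y$ be a unit vector in $\ker d\psi$. The tensors $d\psi\odot\alpha$ are exactly those vanishing on $(y,y)$. So $\sigma$ has a pointwise right inverse $\sigma^{-1}\prec\Lambda^c$: first choose $\nu$ parallel to $\II(y,y)$ to match the $(y,y)$ component, then solve for $\alpha$. On a ball, $\sigma$ also has a real kernel element $A_0=(\alpha_0,\nu_0)\prec\Lambda^c$, where $\nu_0$ is a unit normal field orthogonal to $\II(y,y)$. This is where the fourth dimension is used.

Each application of $\mathcal E\sigma^{-1}$ gains a factor $\tau^{-1}$. Define the linear differential operators
\[
\mathcal G=\sigma^{-1}\sum_{j<3N}(-\mathcal E\sigma^{-1})^j,\qquad\mathcal Ka=aA_0-\mathcal G\mathcal E(aA_0).
\]
Since $(\sigma+\mathcal E)\mathcal G=I-(-\mathcal E\sigma^{-1})^{3N}$, for a tensor $b\prec A$ and a function $a\prec A$ we have
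\begin{equation}\label{eq:lin}
\begin{aligned}
\mathcal Gb&\prec\Lambda^cA,&\qquad(\sigma+\mathcal E)\mathcal Gb-b&\prec\tau^{-3N}A,\\
\mathcal Ka-aA_0&\prec\Lambda^c\tau^{-2}A,&(\sigma+\mathcal E)\mathcal Ka&\prec\tau^{-3N}A .
\end{aligned}
\end{equation}
These operators do not enlarge supports. A subscript will indicate their phase.

\textbf{Step 4: The quadratic term.} For real amplitudes $a_\iota\prec1$ supported in $\supp\chi_\iota$ put
\[
w_\iota=(\sqrt2\mu)^{-1}\mathcal W_{\psi_\iota}\mathcal K_{\psi_\iota}a_\iota,\qquad w=\sum_\iota2\operatorname{Re}w_\iota .
\]
At each point only a bounded number of terms is nonzero. By \eqref{eq:lin} we have $\|\mathcal Lw\|_0\le C\tau^{-3N}$ and
\[
e^{-i\mu\psi_\iota}dw_\iota-\tfrac i{\sqrt2}\,a_\iota\nu_0\,d\psi_\iota\prec\Lambda^c\tau^{-2}.
\]
Expand $Q(w,w)$. The product of $w_\iota$ with its conjugate carries no exponential, while all other products carry a phase from \eqref{eq:phases} or its negative. The terms containing $F_\eps''$ have amplitudes $\prec\Lambda^c\eps\tau^{50m}\prec\Lambda^c\tau^{-2}$. Therefore
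\begin{equation}\label{eq:quad}
Q(w,w)=\sum_\iota\bigl(a_\iota^2d\psi_\iota^2+\mathcal B_\iota(a_\iota,a_\iota)\bigr)+\operatorname{Re}\sum_\psi e^{i\mu\psi}b_\psi .
\end{equation}
Here $b_\psi\prec\Lambda^c$ has compact support in the domain of the admissible phase $\psi$. The $\mathcal B_\iota$ are real bilinear differential operators, and $a\prec A$, $a'\prec A'$ imply $\mathcal B_\iota(a,a')\prec\Lambda^c\tau^{-2}AA'$.

Put $\mathcal T(q)=\sum\mathcal B_\iota(a_\iota(q),a_\iota(q))$. For $q,q'$ as in \eqref{eq:amp} we have $\mathcal T(q)\prec\tau^{-1}$ and $\mathcal T(q)-\mathcal T(q')\prec\tau^{-1}A$. Set
\[
\delta=\tau^{1-N},\qquad q_0=\tfrac12\mathcal L\tilde u+\delta^{-2}\tilde f,\qquad q_{j+1}=q_0-\mathcal T(q_j).
\]
Since $\mathcal L\tilde u-2\tilde g\prec\eps\Lambda$, we have $q_0-\tilde g\prec\tau^{-2}$. By induction, $q_j-\tilde g\prec\tau^{-1}$ and $q_{j+1}-q_j\prec\tau^{-j-1}$ for $j\le3N$. We take $a_\iota=a_\iota(q_{3N})$. Then the first sum in \eqref{eq:quad} equals
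\[
q_{3N}+\mathcal T(q_{3N})=q_0+O(\tau^{-3N}).
\]

\textbf{Step 5: Conclusion.} Define
\[
w'=-\operatorname{Re}\sum_\psi\mathcal W_\psi\mathcal G_\psi b_\psi-\tfrac12\tilde u,\qquad v=\delta w+\delta^2w' .
\]
The last term in $w'$ shrinks the surface slightly, which is why $f$ needs no sign. We have $\|w\|_k+\|w'\|_k\le C_{k,N}\tau^{1+25k}$, and this proves \eqref{eq:v}. By \eqref{eq:lin} and \eqref{eq:quad},
\[
\mathcal Lv+\delta^2Q(w,w)=\delta^2\bigl(q_0-\tfrac12\mathcal L\tilde u\bigr)+O(\tau^{-3N})=\tilde f+O(\tau^{-3N}).
\]
The remaining terms in \eqref{eq:taylor} are $O(\delta^3\tau^{3+75m})=O(\tau^{77m-3N})$. On $C^m$-balls of radius $C\Lambda$, the map $\Phi:C^m\to C^0$ has Lipschitz constant at most $C\Lambda$. Hence \eqref{eq:tails} gives
\[
\|h-\Phi(u+v)\|_0\le C\tau^{77m-3N}.
\]
As $N\ge200m$, this is at most $\tau^{-13(N+1)/5}$ for large $\tau$. Finally, $\|u+v\|_s\le\tau^{20s}+\tau^{25s}\le\tau^{26s}$. This proves \eqref{eq:new}.
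\end{proof}

We enlarge $p$ so that any map within $C^m$-distance $\Lambda^{-p}$ of a $\Lambda/2$-nondegenerate map is $\Lambda$-nondegenerate.

\begin{proof}[Proof of Proposition \ref{prop:exact}]
Take $m=3$, $\eps=0$, $N_0=600$ and $P=8pN_0+1$. Put $h=h_\lambda$, $\Lambda=\lambda^4$, $\tau_0=\Lambda^p$ and $\tau_{j+1}=\tau_j^{13/10}$. For large $\lambda$ the map $u^{(0)}=u_\lambda$ is $\Lambda/2$-nondegenerate, and $(u^{(0)},\tau_0,N_0)$ satisfies \eqref{eq:state}. Fix such a $\lambda$.

Suppose that $(u^{(j)},\tau_j,N_j)$ satisfies \eqref{eq:state}. Let $u^{(j+1)}=u^{(j)}+v_j$ be given by Lemma \ref{lem:newton}. By \eqref{eq:new}, the triple $(u^{(j+1)},\tau_{j+1},N_j)$ satisfies \eqref{eq:state}. Put $N_{j+1}=N_j+1$ if \eqref{eq:state} also holds with $N_j+1$ in place of $N_j$, and $N_{j+1}=N_j$ otherwise. We have
\begin{equation}\label{eq:sum}
\|v_j\|_k\le\tau_j^{3-N_j+25k}\qquad\text{for }k\le s(N_j).
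\end{equation}
In particular the sum of the norms $\|v_j\|_3$ never exceeds $\tau_0^{-1}$. So all iterates are $\Lambda$-nondegenerate, and the construction continues indefinitely.

We claim that $N_j\to\infty$. Otherwise $N_j=N$ for all large $j$. With $s'=s(N+1)$, summing \eqref{eq:v} then gives
\[
\|u^{(j+1)}\|_{s'}\le C\tau_j^{25s'}\le\tau_{j+1}^{20s'}
\]
for large $j$. Eventually $\tau_{j+1}\ge T_{N+1}$ as well, and the required error bound is part of \eqref{eq:new}. So the index would have been raised, a contradiction.

By \eqref{eq:sum}, for each $k$ we now have $\|v_j\|_k\le\tau_j^{-1}$ for all large $j$. Thus $u^{(j)}$ converges in $C^\infty$. The limit induces $h_\lambda$, is $\Lambda$-nondegenerate, and lies within $\tau_0^{-1}\le\lambda^{-1}$ of $u_\lambda$ in $C^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Take $h=g_u$ and fix $\Lambda$ such that $u$ is $\Lambda/2$-nondegenerate. Choose $J$ with $\frac23(\frac{13}{10})^J\ge L$, and then an integer $N\ge200m(\frac{13}{10})^J$. Put $\tau_0=\eps^{-1/(3N)}$ and $\tau_{j+1}=\tau_j^{13/10}$. Then $\eps\le\tau_j^{-51m}$ for $j\le J$.

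Since $\|h-\Phi(u)\|_0\le C\eps$, the triple $(u,\tau_0,N)$ satisfies \eqref{eq:state} for small $\eps$. Apply Lemma \ref{lem:newton} $J$ times with this fixed $N$. By \eqref{eq:v} the increments satisfy
\[
\|v_j\|_{m+k}\le C_k\tau_j^{25k-1}\le C_k\tau_0^{-1}\eps^{-k}.
\]
So for small $\eps$ the iterates stay $\Lambda$-nondegenerate, and the last one has the stated bounds. Its error is at most $\tau_J^{-2N}\le\eps^L$.
\end{proof}

\section{Proof of the main theorem}
It remains to arrange the hypothesis on $B$ in Proposition \ref{prop:corr}. In the next two statements $u$ is an immersion without planar points, $D\subset M$ is a smooth closed disc, and $\varphi$ is curved for $g_u$ near $D$. We assume that
\begin{equation}\label{eq:alt}
e(u)=0,\quad\text{or}\quad g_u\text{ has negative curvature at some point of }M\setminus D .
\end{equation}

\begin{lemma}\label{lem:winding}
Let $\eta>0$. There are an open disc $\Omega\supset D$ bounded by a piecewise smooth Jordan curve, an extension of $\varphi|_D$ which is curved near $\overline\Omega$, and an $\eta$-deformation $u'$ of $u$ with $g_{u'}=g_u$, such that the following holds. If $Y$ is a unit tangent field of the leaves, then $\II_{u'}(Y,Y)$ is nowhere zero on $\partial\Omega$ and has winding number zero in a trivialization of the normal bundle over $\overline\Omega$.
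\end{lemma}

\begin{proof}
Write $\II=\II_u$. We speak of the \emph{negative case} if $g_u$ has negative curvature somewhere outside $D$.

\textbf{Step 1: Extending the phase.} In the negative case, Lemma \ref{lem:sign}(ii) provides a short closed arc $I\subset M\setminus D$, with unit tangent $T$, along which $\II(T,T)\cdot\II$ has signature $(1,1)$. Fix one of the two null line fields of this form. It is transverse to $I$, because the form is positive on $T$.

Since $M\setminus D$ is connected, there is an embedded smooth arc $\Gamma$ which meets $D$ only at its initial point and ends with $I$. We let it start transversally to $\partial D$ and to the leaves. Take tubular coordinates $(s,r)$ with $\Gamma\subset\{r=0\}$. Near the initial point,
\[
\varphi=\varphi_0(s)+\varphi_1(s)r+\varphi_2(s)r^2+r^3\varphi_3(s,r),\qquad\varphi_0'\ne0 .
\]
We extend the four coefficients along $\Gamma$. Extend $\varphi_0$ with $\varphi_0'\ne0$. On $\Gamma$ the kernel of $d\varphi$ is spanned by $y=\partial_r-(\varphi_1/\varphi_0')\partial_s$, and we extend $\varphi_1$ so that $y$ lies in the chosen null line field on $I$. On $\Gamma$ the value $\nabla^2\varphi(y,y)$ is $2\varphi_2$ plus an expression in $\varphi_0$ and $\varphi_1$. We extend $\varphi_2$ so that this value never vanishes, and extend $\varphi_3$ arbitrarily.

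Now $\varphi$ is curved on a neighbourhood of $D\cup\Gamma$, which we may take to be an open disc. After shortening $I$, this neighbourhood contains a smooth closed disc $D'$ with $D\subset\operatorname{int}D'$ and $I\subset\partial D'$: enlarge $D$ slightly and attach a thin finger along $\Gamma$, one side of which runs along $I$. If we are not in the negative case, $D'$ is just a slight enlargement of $D$, and there is no arc $I$.

\textbf{Step 2: The polygon.} Use tubular coordinates along $\partial D'$. At each point at most two directions are asymptotic. So for some $k\in\{1,2,3\}$ neither of the slopes $\pm k$ is asymptotic near that point. Subdivide $\partial D'$, apart from $I$, into short intervals, and replace each by an outward tent with such slopes $\pm k$. If the intervals are short enough, we obtain a Jordan curve $\partial\Omega$ with $D\subset\Omega$, such that $\varphi$ is curved near $\overline\Omega$. It consists of finitely many smooth closed edges, none of which has an asymptotic tangent. In the negative case $I$ is one of them.

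On an edge with unit tangent $T$, let $\mathbf n=\II(T,T)/|\II(T,T)|$, and let $\nu$ be a unit normal field orthogonal to $\mathbf n$. Write
\[
B=\II(Y,Y)=b_1\mathbf n+b_2\nu .
\]
The quadratic form $\mathbf n\cdot\II$ is nonzero. So after a $C^2$-small change of $\varphi$ near the vertices, we may assume that $b_1\ne0$ at both ends of every edge. In the negative case $b_1$ still vanishes on a closed subarc $I'$ in the interior of $I$.

\textbf{Step 3: Bending along the edges.} Call a normal field $B'$ along $\partial\Omega$ \emph{attainable} if on every edge $B'=b_1\mathbf n+b_2'\nu$, where $b_2'-b_2$ is smooth and compactly supported in the part of the open edge on which $Y$ is transverse to $T$.

There is a nowhere zero attainable field. Indeed, $\{b_1=0\}$ is a compact subset of that part of the edge, since $b_1>0$ where $Y$ is parallel to $T$. We take $b_2'=1$ near this set.

Every attainable field can be realized approximately. Let $\psi$ be a defining function of an edge. On a thin neighbourhood of $\supp(b_2'-b_2)$ the level curves of $\psi$ are not asymptotic. We choose these neighbourhoods pairwise disjoint, each meeting $\partial\Omega$ only in its own edge. Apply Proposition \ref{prop:bend} on their union, with the phase $\psi$ and with a compactly supported extension $t$ of $(b_2'-b_2)/(Y\psi)^2$. Since $\psi=0$ on the edge, we obtain $\II_{u'_\eps}(Y,Y)\to B'$ uniformly on $\partial\Omega$, while $u'_\eps\to u$ in $C^1$. It therefore suffices to find a nowhere zero attainable field with winding number zero.

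\textbf{Step 4: The winding number.} Let $B'$ be the nowhere zero field of Step 3. Suppose first that the curvature is nonnegative on $M\setminus D$, so that $e(u)=0$ by \eqref{eq:alt}. By Lemma \ref{lem:sign}(i) the normal field $H$ has no zeros on $M\setminus\Omega$. Its winding number on $\partial\Omega$ is thus $\pm e(u)=0$. The same lemma gives $H\cdot\mathbf n>0$ and $B'\cdot\mathbf n=b_1\ge0$ on every edge. Hence the segment from $B'$ to $H$ avoids zero, and $B'$ has winding number zero.

In the negative case $B'=\nu$ on $I'$, and we modify the construction there. Let $k\in\mathbb Z$, and let $\beta:I'\to\R$ be smooth, equal to $0$ near one end and to $2\pi k$ near the other. Replace $\varphi$ by $\varphi+\delta\psi f$. Here $\psi$ is a defining function of $I$, and $f$ is an extension of $\sin\beta$ whose support avoids $D$ and meets $\partial\Omega$ only in $I'$. For small $\delta>0$ the new function is still curved. Along $I'$ its leaves are transverse to $T$, with direction
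\[
Y_\delta=Y-\delta\sin\beta\,\frac{Y\psi}{T\varphi}\,T .
\]
The form $\mathbf n\cdot\II$ is nondegenerate and $Y$ is a null vector for it, so $\mathbf n\cdot\II(Y,T)\ne0$. For small $\delta$, the new function $b_1$ on $I'$ is therefore $\sin\beta$ times a nowhere zero function. Set $b_2'=\cos\beta$ on $I'$ and keep $B'$ unchanged elsewhere. The resulting field is attainable for the new phase and is nowhere zero. Its winding number differs from the previous one by $\pm k$, with a sign independent of $k$. A suitable choice of $k$ makes it zero.
\end{proof}

\begin{proposition}[Step]\label{prop:step}
Let $\rho\ge0$ be smooth and supported in the interior of $D$. For every $\eta>0$ there is an $\eta$-deformation of $u$ which induces the metric $g_u+\rho^2d\varphi^2$.
\end{proposition}

\begin{proof}
Take $\Omega$, $\varphi$ and $u'$ from Lemma \ref{lem:winding}, with $\eta/3$ in place of $\eta$. The tensor $\rho^2d\varphi^2$ is unchanged. Choose a closed annular collar $A\subset\overline\Omega\setminus D$ of $\partial\Omega$ on which $\II_{u'}(Y,Y)\ne0$. This field has a continuous real argument on $A$, because its winding number is zero. Let $0\le\chi\in C_c^\infty(\Omega)$ be positive on the closure of $\Omega\setminus A$.

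Apply Proposition \ref{prop:exact} to the constant family $u_\lambda=u'$ and to
\[
h_\lambda=g_u-\lambda^{-P}\chi^2d\varphi^2 .
\]
We obtain an immersion $u''$ inducing $h_\lambda$, with $\|u''-u'\|_3\le\lambda^{-1}$. Fix $\lambda$ so large that $u''$ is an $\eta/3$-deformation of $u'$, that $\varphi$ is curved for $h_\lambda$ on $\overline\Omega$, and that $\II_{u''}(Y,Y)$ is nonzero with a continuous argument on $A$.

The function $\rho'=(\rho^2+\lambda^{-P}\chi^2)^{1/2}$ is smooth, since $\chi>0$ on $\supp\rho$. It has compact support in $\Omega$, and its zeros in $\Omega$ lie in $O=\operatorname{int}A$. Proposition \ref{prop:corr} gives an $\eta/3$-deformation of $u''$ which induces
\[
h_\lambda+(\rho')^2d\varphi^2=g_u+\rho^2d\varphi^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (i). Apply Proposition \ref{prop:prep} with $\eta/2$. Then add the tensors $\rho_j^2d\varphi_j^2$ one after another by Proposition \ref{prop:step}, each time with tolerance $\eta/(2n)$. Deformations preserve the normal Euler number, so Proposition \ref{prop:prep} guarantees the hypotheses, including \eqref{eq:alt}, at every step. The final map is an $\eta$-deformation of $u_0$ and induces $h_n=g$.

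Conversely, suppose that (ii) holds and that $g$ has nonnegative curvature. By Lemma \ref{lem:sign}(i), the field $H$ of an isometric immersion $u$ without planar points is a nowhere zero normal field. Hence $e(u_0)=e(u)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Every closed surface embeds smoothly in $\R^4$. After scaling and translation, such an embedding is strictly short and lies in the given ball. It remains to check condition (i) of Theorem \ref{thm:main}.

If $M$ is orientable, then $e(u_0)=0$. If $\chi(M)<0$, the curvature is negative somewhere by the Gauss--Bonnet theorem. For $\R P^2$ this is our assumption. For the Klein bottle we use the embedding
\[
(x,y)\mapsto\bigl((2+\cos y)\cos x,\ (2+\cos y)\sin x,\ \sin y\cos\tfrac x2,\ \sin y\sin\tfrac x2\bigr).
\]
Its image lies in the boundary of the unit tube around a circle of radius $2$. The outer normal of the tube is a nowhere zero normal field, so $e(u_0)=0$.
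\end{proof}

\section{Extension to Surfaces with Boundary}
In the presence of a boundary there is no exceptional case.

\begin{theorem}
Every compact connected Riemannian surface with nonempty smooth boundary has a smooth isometric embedding into every open ball of $\R^4$.
\end{theorem}

\begin{proof}
Attach to each boundary circle a surface of genus two with a disc removed, and extend the metric smoothly. The resulting closed surface has negative Euler characteristic, so Corollary \ref{cor:main} applies.
\end{proof}

\end{document}
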